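\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assu}{Assumption}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}

\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\kb}[2]{|#1\rangle\langle#2|}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
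\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\pc}{\varphi_{\mathrm c}}

\title{Fragmentation of two-dimensional Bose gases\\ at the blow-up time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ bosons in the plane with an attractive interaction of range $N^{-\beta}$, $\beta>1/4$, and an initial condensate for which the focusing cubic NLS blows up at a time $T$ in the stable log-log regime. We prove that the collapse destroys complete Bose--Einstein condensation. Complete condensation persists as long as $T-t\gg N^{-1/2}\log\log N$. On this time scale the condensate splits into two fragments, with an explicit crossover. At time $T$, infinitely many modes are macroscopically occupied. These statements follow from one approximation theorem: as long as it has not collapsed, the gas follows the NLS solution shifted in time by a Gaussian random variable of order $N^{-1/2}$.
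\end{abstract}

\section{Introduction}

Bose--Einstein condensates with attractive interactions can collapse, and experiments show that a large part of the condensate is lost when they do \cite{Don}. In two dimensions, the effective description of such a gas is the focusing cubic nonlinear Schr\"odinger equation (NLS). Its stable blow-up mechanism was analyzed by Merle and Rapha\"el \cite{MR1,MR2,MR3,MR4,MR5}. A core with the mass $a^\ast$ of the ground state $Q$ shrinks to a point according to the log-log law, while the rest of the solution converges in $L^2$.

The focusing NLS was derived from the many-body Schr\"odinger equation in \cite{CH,JP,NN}. These works assume that the negative part of the interaction satisfies $\int w_-<a^\ast$. Under the same condition, Reichmann \cite{Rei} recently treated interactions of range $N^{-\beta}$ for all $\beta>0$, as well as some exponentially small ranges. The condition excludes blow-up. Bo{\ss}mann, Dietze and Nam \cite{BDN} removed it for $\beta<3/2$, with the stated aim of understanding the collapse experiments. They proved that condensation persists at every fixed time before the blow-up time $T$. They deduced that the kinetic energy per particle diverges if $t\to T$ and $N\to\infty$ sufficiently fast, as was shown for boson stars in \cite{MS}.

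All these results establish persistence of condensation, and none of them tells what the blow-up does to the condensate. The many-body evolution is global. It is therefore conceivable that the gas stays condensed and that only the equation for the condensate wave function ceases to be valid.

We show that this is not the case. We follow the many-body dynamics into the window $|T-t|=O(N^{-1/2})$, where the number of excitations is of order $N$, and we compute the reduced density matrices in the regime where condensation breaks down. To our knowledge, this is the first proof that stable NLS blow-up causes a macroscopic loss of Bose--Einstein condensation.

The mechanism is a quantum version of the loss of phase of collapsing waves. For classical perturbations of the NLS, this effect was found by Merle \cite{Mer} for minimal mass solutions (see also \cite{MRS}), and it was studied asymptotically, numerically and experimentally in \cite{FK,Shim}. In our setting no perturbation is added. The noise consists of the Gaussian fluctuations of a condensate \cite{BKS}, which the collapse amplifies.

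\subsection{Setting}

We study the evolution $\Psi_N(t)=\ee^{-\ii tH_N}\varphi_0^{\otimes N}$ in $L^2_{\mathrm s}(\R^{2N})$, where
\[
H_N=\sum_{j=1}^N(-\Delta_j)+\frac1{N-1}\sum_{j<k}w_N(x_j-x_k).
\]
Let $Q$ be the positive radial solution of $-\Delta Q+Q=Q^3$ in $H^1(\R^2)$, and let $a^\ast=\|Q\|^2$.

\begin{assu}\label{A1}
We have $w_N(x)=N^{2\beta}w(N^\beta x)$ with $1/4<\beta<\infty$. The function $w\in C^1_{\mathrm c}(\R^2)$ is real and even, and $g:=-\int w>a^\ast$.
\end{assu}

Let $\varphi$ be the maximal solution of
\begin{equation}\label{NLS}
\ii\partial_t\varphi=-\Delta\varphi-g|\varphi|^2\varphi,\qquad\varphi(0)=\varphi_0,
\end{equation}
with energy $E(\varphi)=\|\nabla\varphi\|^2-\frac g2\|\varphi\|_{L^4}^4$. To describe its blow-up, we use the profiles $Q_b=\ee^{-\ii b|y|^2/4}P_b$ of \cite[Proposition~1]{MR4}. For small $b>0$, the function $P_b$ is real, radial, supported in $\{|y|\le2/b\}$ and $C^1$ in $b$. It satisfies
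\begin{equation}\label{profile}
\begin{gathered}
\big\|\Delta P_b-P_b+\tfrac{b^2}4|y|^2P_b+P_b^3\big\|_{L^\infty}\le\ee^{-c/b},\\
\lim_{b\to0}\big(\|\ee^{|y|/2}(P_b-Q)\|_{C^3}+\|\ee^{|y|/2}\partial_bP_b\|_{C^1}\big)=0 .
\end{gathered}
\end{equation}
Given parameters $\lambda(t)>0$, $x(t)\in\R^2$ and $\theta(t)\in\R$, we define the rescaled time $s$ by $\dd s/\dd t=\lambda^{-2}$ and set
\[
(\cR_tv)(y)=\lambda\ee^{-\ii\theta}v(x(t)+\lambda y),\qquad U=\sqrt g\,\cR_t\varphi(t),\qquad\pc(t)=g^{-1/2}\cR_t^{-1}Q .
\]
We call $\pc$ the core. Its mass is $m:=a^\ast/g\in(0,1)$.

\begin{assu}[Log-log regime]\label{A2}
The datum $\varphi_0$ is normalized in $L^2$ and belongs to $H^k(\R^2)$ for all $k$. The solution blows up at a time $0<T<\infty$. There are $c>0$ and $C^1$ functions $\lambda,b,x,\theta$ on an interval $[t_0,T)$ such that, with $\tau=T-t$,
\begin{equation}\label{mod}
\|\nabla(U-Q_b)\|+|\lambda_s/\lambda+b|+|b_s|+|x_s|/\lambda+|\theta_s-1|\le\ee^{-c/b}.
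\end{equation}
Moreover, as $t\to T$,
\begin{equation}\label{loglog}
0<b\to0,\qquad\lambda^2=\frac{(2\pi+o(1))\,\tau}{\log|\log\tau|},\qquad\varphi(t)-\pc(t)\to\varphi_\ast\ \text{ in }L^2 .
\end{equation}
\end{assu}

\begin{rems}
\begin{enumerate}
\item By the theorem of Merle and Rapha\"el, there is a universal $\alpha^\ast>0$ such that \emph{Assumption~\ref{A2} holds for every normalized $\varphi_0\in\bigcap_kH^k$ with $E(\varphi_0)<0$, provided $a^\ast<g<a^\ast+\alpha^\ast$}. An example is $\varphi_0=Q/\|Q\|$. The blow-up and its rate are proved in \cite{MR1,MR2,MR3,MR4}, and the convergence to $\varphi_\ast$ in \cite{MR5}. The bound \eqref{mod} combines the modulation estimates \cite[Lemma~5]{MR4} with the pointwise control of $U-Q_b$ in the log-log regime; see \cite{MR4,MR5} and the formulation in \cite{PR,CR}. In two dimensions these works use a spectral property that was verified, with numerical assistance, in \cite{FMR}.
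\item Our proofs use only \eqref{profile} and Assumptions~\ref{A1} and~\ref{A2}. They require neither an upper bound on $g$ nor a pointwise sign of $w$.
\end{enumerate}
\end{rems}

\subsection{Notation}

Constants $C,c>0$ do not depend on $N$ or $t$. Inner products are antilinear in the first argument, $\|\cdot\|$ is the $L^2$-norm, and $(\cdot,\cdot)$ is the pairing of real functions. We write $\Lambda=1+y\cdot\nabla$, $L=2+|\log\tau|$, $D=1-\lambda^2\Delta$ and $\|v\|_t=\|D^{1/2}v\|=\|\cR_tv\|_{H^1}$. The $k$-particle reduced density matrix of $\Psi_N(t)$, with trace one, is $\gamma_N^{(k)}(t)$. The eigenvalues of a positive compact operator $\gamma$ are $\mu_1(\gamma)\ge\mu_2(\gamma)\ge\dots$. We fix $t_-<0$ in the lifespan of $\varphi$ and extend $\lambda,b,x,\theta$ to admissible $C^1$ functions on $[t_-,T)$.

\section{Main results and proof strategy}

\subsection{Main results}

The linearization of \eqref{NLS} around $\varphi$ is
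\begin{equation}\label{lin}
\ii\partial_tv=-\Delta v-g\big(2|\varphi|^2v+\varphi^2\overline v\big).
\end{equation}
We will show in Lemma~\ref{lem:unstable} that there is a unique $f_\ast\in L^2(\R^2)$ such that every $H^1$ solution of \eqref{lin} satisfies
\begin{equation}\label{fstar}
\lim_{t\to T}\tau^{3/4}\big\|v(t)-2\Re\langle f_\ast,v(0)\rangle\,\partial_t\varphi(t)\big\|=0 .
\end{equation}
Since $\|\partial_t\varphi\|\ge c/\tau$, this means that to leading order a perturbation of the datum only shifts the solution in time. Let $\sigma>0$ be the norm of the component of $f_\ast$ orthogonal to $\varphi_0$, and let $Z$ be a centered Gaussian random variable with variance $\sigma^2$. We extend $\varphi$ by zero outside its lifespan and define
\[
\overline\gamma_N^{(k)}(t)=\mathbb E\,\kb{\varphi(t+N^{-1/2}Z)^{\otimes k}}{\varphi(t+N^{-1/2}Z)^{\otimes k}} .
\]

\begin{thm}[Gaussian law of the collapse]\label{thm}
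Under Assumptions~\ref{A1} and~\ref{A2}, for every $k\ge1$,
\begin{equation}\label{main}
\lim_{N\to\infty}\ \sup_{t\ge0}\ \Tr\big(\gamma_N^{(k)}(t)-\overline\gamma_N^{(k)}(t)\big)_-=0 ,
\end{equation}
where $(\cdot)_-$ denotes the negative part. Equivalently, uniformly in $t\ge0$,
\[
\Tr\big|\gamma_N^{(k)}(t)-\overline\gamma_N^{(k)}(t)\big|=\mathbb P\big(t+N^{-1/2}Z\ge T\big)+o(1).
\]
\end{thm}

\begin{rems}
\begin{enumerate}
\item The gas behaves as if it collapsed at the random time $T-N^{-1/2}Z$. The theorem identifies the whole part of the density matrices that has not collapsed. It gives no information on the collapsed part. In particular, the behavior at a fixed time $t>T$ remains open.
\item When $T-t$ is of order $N^{-1/2}$, the core has size $N^{-1/4}$ up to a double logarithm. The condition $\beta>1/4$ says that the range of the interaction is smaller than this. We do not treat exponential scalings or external potentials.
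\item Taking $v=\partial_t\varphi$ in \eqref{fstar} gives a time--energy uncertainty relation. Namely, $2\sigma\Delta E\ge1$, where $\Delta E$ is the norm of the component of $\partial_t\varphi(0)$ orthogonal to $\varphi_0$.
\end{enumerate}
\end{rems}

The first consequence is the exact time at which the condensate breaks.

\begin{cor}[Fragmentation]\label{cor1}
Let $t_N\ge0$ satisfy $\sqrt N(T-t_N)\to\infty$ and
\[
\frac{\sqrt N\,(T-t_N)}{\log\log N}\to r\in[0,\infty].
\]
\begin{enumerate}[(i)]
\item If $r=\infty$, then $\gamma_N^{(1)}(t_N)-\kb{\varphi(t_N)}{\varphi(t_N)}\to0$ in trace norm.
\item If $r<\infty$, let $d=\exp(-\sigma^2/(8\pi^2r^2))$, with $d=0$ for $r=0$. Then, in trace norm and with $\pc=\pc(t_N)$,
\[
\gamma_N^{(1)}(t_N)=\kb\pc\pc+\kb{\varphi_\ast}{\varphi_\ast}+d\big(\kb\pc{\varphi_\ast}+\kb{\varphi_\ast}\pc\big)+o(1).
\]
The two largest eigenvalues converge to $\frac12\big(1\pm\sqrt{1-4m(1-m)(1-d^2)}\big)$. For $r=0$ these are $a^\ast/g$ and $1-a^\ast/g$.
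\end{enumerate}
\end{cor}

Closer to $T$, the core itself fragments.

\begin{cor}[The gas at the blow-up time]\label{cor2}
If $\sqrt N(T-t_N)$ has a finite limit, then
\[
\liminf_{N\to\infty}\mu_j\big(\gamma_N^{(1)}(t_N)\big)>0\qquad\text{for every }j\ge1 .
\]
For $t_N=T$, this limit inferior is at least $c_j\,a^\ast/g$ with universal constants $c_j>0$. In particular, there is no complete condensation at time $T$, in any one-body state.
\end{cor}

\subsection{Roadmap of the proof}

A Gr\"onwall argument with unspecified constants loses a factor $\ee^{Cs}$. This grows faster than any power of $1/\tau$, so it cannot reach $\tau=N^{-1/2}$. We need the exact growth rates.

After collecting bounds on $\varphi$ in Section~\ref{sec:nls}, we find these rates in Section~\ref{sec:lin}. Up to arbitrarily small powers of $\tau$, solutions of \eqref{lin} grow like $\tau^{-1}$ in the direction $\partial_t\varphi$, and at most like $\tau^{-1/2}$ on a complementary hyperplane. The proof uses a mixed energy--virial form, an idea we borrow from \cite{RS}.

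In Section~\ref{sec:bog} we quantize this form. The resulting $N$-body operator controls the kinetic energy of the excitations and has the same growth rates, but only on states with $o(N)$ excitations. In \cite{NN,BDN,Rei} such a restriction is enforced by truncating the generator. In Section~\ref{sec:damp} we instead add a damping term that grows exponentially with the number of excitations. The comparison with the true dynamics then requires no stability of $H_N$ and no upper bound on $\beta$.

The state $\Psi_N(t)$ itself does not stay close to any condensate. In Section~\ref{sec:con} we therefore write $\varphi_0^{\otimes N}$ as a superposition of squeezed states, each of which has a time shift that is sharp on the scale $N^{-1/2}$. Each of them stays condensed in its own time translate of $\varphi$ until $\tau\ll N^{-1/2}$. Recombining them proves Theorem~\ref{thm}.

\section{Nonlinear Schr\"odinger equation}\label{sec:nls}

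We write $\epsilon=U-Q_b$ and $U'=\sqrt g\,\lambda^2\cR_t\partial_t\varphi=\ii(\Delta U+|U|^2U)$.

\begin{lem}\label{lem:nls}
We have $\|U\|_{H^1}\le C$ and $\|U\|_{H^k}\le C_kL^{C_k}$ for all $k$. As $t\to T$,
\begin{equation}\label{blaw}
\frac b{\lambda^2}=\frac{1+o(1)}{2\tau},\qquad b=\frac{\pi+o(1)}{\log L}.
\end{equation}
Moreover, there is $p>2$ such that, for $t$ near $T$,
\begin{equation}\label{small}
\|\epsilon\|_{L^\infty}+\|\nabla\epsilon\|+\|\nabla\epsilon\|_{L^p}+\|U'-\ii U-b\Lambda Q_b-\ii\Delta\epsilon\|_{L^\infty}\le L^{-c}.
\end{equation}
\end{lem}

Note that $\ee^{-c/b}\le L^{-c'}$ near $T$, and that $L^{-c}=o(b^n)$ for every $n$.

\begin{proof}
The $H^1$ bound follows from \eqref{mod} and conservation of mass. By \eqref{mod}, both $\log\lambda^2$ and $\log(\lambda^2/b)$ have $s$-derivative $-(2+o(1))b$. Hence $\lambda$ is decreasing near $T$, $\lambda^2/b\to0$, and $\partial_t(\lambda^2/b)=-2+o(1)$. Together with \eqref{loglog}, this gives \eqref{blaw} and $|s|\le CL^2$.

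For the higher norms we use modified energies as in \cite{PTV}. Let $k\ge2$, and let $u$ be a smooth solution of $\ii u_t=-\Delta u-|u|^2u$ with $\|u(0)\|_{H^1}\le C$. Put $y_0=1+\|\nabla^ku(0)\|$. By the local theory \cite{Caz} and interpolation, on a time interval $[0,d_0]$ that depends only on $C$,
\[
\|u\|_{L^\infty_tH^j}+\|u\|_{L^4_tW^{j,4}}\le Cy_0^{(j-1)/(k-1)},\qquad1\le j\le k .
\]
A derivative $z$ of $u$ of order $k-1$ solves $\ii z_t=-\Delta z-2|u|^2z-u^2\bar z-\rho$. Here $\rho$ is cubic in $u$, with $k-1$ derivatives in total and at most $k-2$ on each factor. The time derivative of
\[
\|\nabla z\|^2-\int\big(2|u|^2|z|^2+\Re(\bar u^2z^2)+2\Re(\bar\rho z)\big)
\]
falls only on the coefficients $u$ and $\rho$. It consists of two kinds of terms. The quartic terms have $2k$ derivatives, at most $k$ on each factor, and at least three differentiated factors. By the $L^4_{t,x}$ bounds, their time integrals are $O(y_0^{(2k-3)/(k-1)})$. The sextic terms have $2k-2$ derivatives, at most $k-1$ on each factor, and at least two differentiated factors. By $H^{2/3}\subset L^6$, they are $O(y_0^{(2k-8/3)/(k-1)})$. The quartic correction in the energy itself is estimated in the same way with $H^{1/2}\subset L^4$. Therefore
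\[
\|\nabla^ku(t)\|^2\le\|\nabla^ku(0)\|^2+Cy_0^{2-c_k},\qquad0\le t\le d_0,
\]
with $c_k>0$.

We apply this to the rescalings of $\sqrt g\varphi$ at the times $t_{n+1}=t_n+d_0\lambda(t_n)^2$. Since $\lambda$ decreases, passing to the next scale does not increase $\|\nabla^kU\|$. After $n$ steps we thus have $\|\nabla^kU\|\le Cn^{1/c_k}$. Each step increases $s$ by at least $d_0$, so $n\le CL^2$.

Finally, $\|\epsilon\|\le C$, $\|\nabla\epsilon\|\le L^{-c}$ and $\|\epsilon\|_{H^2}\le L^C$. By interpolation, $\|\nabla\epsilon\|_{H^\eta}\le L^{-c/2}$ for small $\eta>0$. The Sobolev and Gagliardo--Nirenberg inequalities give the bounds on $\epsilon$ in \eqref{small}. The last bound follows because $\Delta Q_b-Q_b+\ii b\Lambda Q_b+|Q_b|^2Q_b=O(\ee^{-c/b})$ by \eqref{profile}.
\end{proof}

\section{Linearized equation}\label{sec:lin}

The flow of \eqref{lin} preserves $H^1$ and $H^2$ and conserves $\Im\langle v,\tilde v\rangle$. The functions $\ii\varphi$ and $\partial_t\varphi$ are solutions. If $v$ is a solution, then $\eta=\cR_tv$ satisfies
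\begin{equation}\label{eta}
\eta_s=\ii\big(\Delta\eta+2|U|^2\eta+U^2\bar\eta\big)-\ii\theta_s\eta+\frac{\lambda_s}\lambda\Lambda\eta+\frac{x_s}\lambda\cdot\nabla\eta .
\end{equation}
We define
\[
\cV(U_1,U_2;\eta)=\int\big(2\Re(\overline{U_1}U_2)|\eta|^2+\Re(\overline{U_1U_2}\,\eta^2)\big).
\]
Let $\varrho$ be the radial, exponentially decaying solution of $(-\Delta+1-3Q^2)\varrho=|y|^2Q$. We use the following coercivity property; see \cite{Wei} and \cite[Lemma~3.2]{RS}. For some $C_0>0$ and all $\eta=\eta_1+\ii\eta_2\in H^1$,
\begin{multline}\label{coerc}
\cC(\eta):=\|\eta\|_{H^1}^2-\cV(Q,Q;\eta)\\
+C_0\big[(Q,\eta_1)^2+(|y|^2Q,\eta_1)^2+|(yQ,\eta_1)|^2+(\varrho,\eta_2)^2\big]\ge c\|\eta\|_{H^1}^2 .
\end{multline}
Write $\ee^{\ii b|y|^2/4}\eta=\zeta_1+\ii\zeta_2$ with real $\zeta_1,\zeta_2$, and set
\begin{gather*}
J_1=(P_b,\zeta_1),\qquad J_2=(|y|^2P_b,\zeta_1),\qquad J_3=(\Lambda P_b,\zeta_2),\\
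J_4=(yP_b,\zeta_1),\qquad J_5=(\nabla P_b,\zeta_2),\qquad J_6=(\varrho,\zeta_2),\\
I_0=b^{-5}J_1,\qquad I_\pm=b^{-2}(J_2\mp2J_3/b),\qquad\tilde I_\pm=b^{-2}(J_4\mp2J_5/b).
\end{gather*}
Let $|I|^2=I_0^2+I_+^2+I_-^2+|\tilde I_+|^2+|\tilde I_-|^2$. Fix the gradient $Y_1$ of a smooth radial function such that $Y_1(y)=y$ for $|y|\le1$, $|Y_1|$ is constant for $|y|\ge2$, and $0\le\nabla Y_1\le1$ as a matrix. With $Y=RY_1(\cdot/R)$, our Lyapunov form is
\begin{equation}\label{Q}
\cQ_t(v)=\|\eta\|_{H^1}^2-\cV(U,U;\eta)+b\Im\int\bar\eta\,Y\cdot\nabla\eta+C_0J_6^2+|I|^2+\mu(t)\|\eta\|^2 .
\end{equation}

\begin{lem}[Growth rates]\label{lem:Q}
Let $0<\nu<1/10$. One can choose $R$, and a $C^1$ function $\mu\ge0$ that vanishes near $T$, such that
\[
c\|v\|_t^2\le\cQ_t(v)\le CL^C\|v\|_t^2\qquad\text{on }[t_-,T).
\]
Along solutions of \eqref{lin}, we have $|\dd\cQ/\dd t|\le C\cQ$ on compact subintervals. For $t$ near $T$,
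\begin{equation}\label{rates}
\Big|\frac{\dd\cQ}{\dd t}\Big|\le\frac{2+\nu}\tau\cQ,\qquad\frac{\dd\cQ}{\dd t}\le\frac{(1+\nu)\cQ+I_+^2}\tau,\qquad\frac{\dd I_+}{\dd t}=\frac{I_++o(1)\cQ^{1/2}}\tau .
\end{equation}
\end{lem}

\begin{proof}
The terms $o(\cdot)$ refer to $t\to T$ at fixed $R$. In Steps 1--3 we take $\mu=0$.

\paragraph{Step 1: Coercivity.}
We have $J_1^2+J_2^2+|J_4|^2\le Cb^4|I|^2$. By \eqref{profile}, \eqref{small} and \eqref{coerc},
\begin{equation}\label{QC}
\cQ=(1+o(1))\big(\cC(\eta)+|I|^2\big).
\end{equation}
Take a smooth partition $\chi_1^2+\chi_2^2=1$ on scale $R$, with $\chi_1=1$ for $|y|\le R/2$ and $\chi_1=0$ for $|y|\ge R$. The IMS formula, the decay of $Q$ and $\varrho$, and $\cC(\chi_1\eta)\ge0$ give
\begin{equation}\label{ext}
\int_{|y|\ge R}|\nabla\eta|^2\le\cC(\eta)+CR^{-2}\|\eta\|^2 .
\end{equation}

\paragraph{Step 2: The energy and virial terms.}
The form $\mathcal H=\|\nabla\eta\|^2-\cV(U,U;\eta)$ is $\lambda^2$ times the Hamiltonian of \eqref{lin}. Hence
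\[
\mathcal H_s=2\frac{\lambda_s}\lambda\mathcal H-2\cV(U,U';\eta),\qquad\partial_s\|\eta\|^2=2\cV(U,\ii U;\eta).
\]
By \eqref{small}, we may replace $U'-\ii U$ by $b\Lambda Q_b$. Indeed, one integration by parts gives $|\cV(U,\ii\Delta\epsilon;\eta)|\le C\|\nabla\epsilon\|_{L^p}\|\eta\|_{H^1}^2$. Thus
\[
\partial_s\big(\mathcal H+\|\eta\|^2\big)=-2b\|\nabla\eta\|^2-2b\,\cV(Q,y\cdot\nabla Q;\eta)+o(b)\|\eta\|^2_{H^1}.
\]
The local conservation law for the momentum in \eqref{eta} gives
\begin{multline*}
\partial_s\Im\int\bar\eta\,Y\cdot\nabla\eta=2\int\nabla\bar\eta\cdot(\nabla Y)\nabla\eta-\frac12\int(\Delta\operatorname{div}Y)|\eta|^2\\
+2\cV(U,Y\cdot\nabla U;\eta)+O(b)\|\eta\|_{H^1}^2 .
\end{multline*}
The last term comes from the motion of the frame, and we used that $Y$, $\nabla Y$ and $y\cdot\nabla Y$ are bounded. Since $Y=y$ for $|y|\le R$, the potential terms cancel up to $O(\ee^{-cR})+o(1)$. The $s$-derivative of the first three terms of \eqref{Q} is therefore
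\begin{equation}\label{local}
-2b\int\nabla\bar\eta\cdot(1-\nabla Y)\nabla\eta+\big(O(R^{-2})+o(1)\big)b\|\eta\|_{H^1}^2 .
\end{equation}

\paragraph{Step 3: The finite-rank terms.}
Let $L_-=-\Delta+1-\frac{b^2}4|y|^2-P_b^2$ and $L_+=L_--2P_b^2$. We test \eqref{eta} against the exponentially decaying functions that define the $J_j$. By \eqref{mod} and \eqref{small}, up to errors $O(L^{-c})\|\eta\|_{H^1}$, it reads
\[
\partial_s\zeta_1=L_-\zeta_2,\qquad\partial_s\zeta_2=-L_+\zeta_1 .
\]
Up to errors of the same size, \eqref{profile} implies
\begin{gather*}
L_-P_b=0,\qquad L_-(|y|^2P_b)=-4\Lambda P_b,\qquad L_+\Lambda P_b=-2P_b+b^2|y|^2P_b,\\
L_-(yP_b)=-2\nabla P_b,\qquad L_+\nabla P_b=\tfrac{b^2}2yP_b .
\end{gather*}
Consequently, up to $O(L^{-c})\|\eta\|_{H^1}$,
\[
\partial_sJ_1=0,\quad\partial_sJ_2=-4J_3,\quad\partial_sJ_3=2J_1-b^2J_2,\quad\partial_sJ_4=-2J_5,\quad\partial_sJ_5=-\tfrac{b^2}2J_4 .
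\]
Since $P_b-Q=o(b)$ by \eqref{profile}, we also have $\partial_sJ_6=-J_2+o(b)\|\eta\|_{H^1}$. Now $J_2=O(b^2|I|)$ and $b^{-3}J_1=b^2I_0$. Hence, up to $o(b)\cQ^{1/2}$,
\[
\partial_sI_\pm=\pm2bI_\pm,\qquad\partial_s\tilde I_\pm=\pm b\tilde I_\pm,\qquad\partial_sI_0=0,\qquad\partial_sJ_6=0 .
\]

\paragraph{Step 4: Conclusion.}
Together with \eqref{local}, this shows that
\[
b^{-1}\cQ_s=-2\int\nabla\bar\eta\cdot(1-\nabla Y)\nabla\eta+4(I_+^2-I_-^2)+2(|\tilde I_+|^2-|\tilde I_-|^2)+\big(O(R^{-2})+o(1)\big)\cQ .
\]
The integral is non-negative and is bounded by \eqref{ext}. For large $R$, \eqref{rates} follows from \eqref{QC} and \eqref{blaw}. On the remaining compact time interval we choose $\mu$ so large that $\cQ_t$ is coercive. The identities in Step 2 and equation \eqref{eta} give $|\dd\cQ/\dd t|\le C\cQ$ there.
\end{proof}

We now separate the fastest direction from the others.

\begin{lem}[The time shift]\label{lem:unstable}
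For $t_1$ near $T$, with $\tau_1=T-t_1$, there is $f=f_{t_1}\in C([t_-,t_1];H^2)$, independent of $\nu$, such that $\ii f$ solves \eqref{lin}. The functional $\cT(v)=2\Re\langle f(t),v(t)\rangle$ is constant along solutions and has the following properties.
\begin{enumerate}[(i)]
\item $\cT(\ii\varphi)=0$, $\cT(\partial_t\varphi)=1$, and $\|f(t)\|_t\le C_\nu\,\tau\,\tau_1^{-\nu}$ for every small $\nu>0$.
\item If $t_1$ is close enough to $T$, depending on $\nu$, then on $[t_-,t_1]$ all solutions satisfy
\[
\frac{\dd\cQ}{\dd t}\le\Big(\frac{1+5\nu}\tau+C\Big)\cQ+CL^C\tau^{-3}\,\cT(v)^2 .
\]
\item There is a unique $f_\ast\in L^2$ satisfying \eqref{fstar}. We have $\|f_{t_1}(0)-f_\ast\|\le C\tau_1^{1/5}$ and $\sigma>0$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $(\Lambda P_b,P_b)=0$, $(|y|^2P_b,\Lambda P_b)=-\|yP_b\|^2$ and $(\varrho,Q)=\frac12\|yQ\|^2$. Also,
\[
\ee^{\ii b|y|^2/4}(\ii Q_b+b\Lambda Q_b)=b\Lambda P_b+\ii\big(P_b-\tfrac{b^2}2|y|^2P_b\big).
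\]
Evaluating the functionals at $\eta=\ii U$ and $\eta=U'$, we obtain from \eqref{small}
\begin{align*}
I_+(\ii U)&=O(L^{-c}),&J_6(\ii U)&=\tfrac12\|yQ\|^2+o(1),\\
I_+(U')&=-(2+o(1))b^{-1}\|yQ\|^2,&J_6(U')&=O(1).
\end{align*}
At time $t_1$, let $\cT$ be the multiple of $I_+-c_1J_6$ with $\cT(\partial_t\varphi)=1$, where $c_1=I_+(\ii U)/J_6(\ii U)=o(1)$. This defines $f(t_1)$, with $\|\cR_{t_1}f(t_1)\|_{H^2}\le L(t_1)^C\tau_1$. We solve \eqref{lin} backward for $\ii f$. Conservation of $\Im\langle\ii f,v\rangle$ shows that $\cT$ is constant, and the first bound in \eqref{rates} gives (i).

Let $v_0\neq0$ be a solution with $\cT(v_0)=0$. At time $t_1$ it satisfies $I_+^2=c_1^2J_6^2<\nu\cQ$. Whenever $I_+^2=\nu\cQ$ at a time near $T$, \eqref{rates} gives
\[
\frac{\dd}{\dd t}\log I_+^2\ge\frac{2-o(1)}\tau>\frac{1+2\nu}\tau\ge\frac{\dd}{\dd t}\log\cQ .
\]
The cone $\{I_+^2\ge\nu\cQ\}$ is thus forward invariant near $T$. Hence $I_+(v_0)^2\le\nu\cQ(v_0)$ on $[t_\nu,t_1]$, with $t_\nu$ independent of $t_1$. The second bound in \eqref{rates} then yields
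\begin{equation}\label{slow}
\|v_0(t)\|_t\le C\tau^{-1/2-\nu}\|v_0(0)\|_{H^1},\qquad0\le t\le t_1 .
\end{equation}
A general solution is $v=v_0+\cT(v)\partial_t\varphi$, and $\cQ(\partial_t\varphi)\le CL^C\tau^{-2}$ by Lemma~\ref{lem:nls}. Therefore $I_+(v)^2\le4\nu\cQ(v)+CL^C\tau^{-2}\cT(v)^2$ on $[t_\nu,t_1]$, which gives (ii).

For (iii), let $t_1\le t_1'\le t_1+\tau_1/2$, and let $\cT'$ be the functional associated with $t_1'$. Then $\cT(v)-\cT'(v)=\cT(v_0)$ for $v_0=v-\cT'(v)\partial_t\varphi\in\ker\cT'$. Evaluating at time $t_1$ and using (i) and \eqref{slow}, we get
\[
\|f_{t_1}(0)-f_{t_1'}(0)\|_{H^{-1}}\le C\tau_1^{1/2-3\nu}.
\]
The $H^1$ norm of this difference is at most $C\tau_1^{-\nu}$, so its $L^2$ norm is at most $C\tau_1^{1/4-2\nu}$. Summing dyadically gives a limit $f_\ast$ with the stated rate, and $\|f_{t_1}(0)-f_\ast\|_{H^{-1}}\le C\tau_1^{1/2-3\nu}$. This bound and \eqref{slow} at $t=t_1$ prove \eqref{fstar}. Uniqueness follows from $\|\partial_t\varphi\|\ge c/\lambda^2$. Finally, $2\Re\langle f_\ast,\partial_t\varphi(0)\rangle=1$, while $\Im\langle f_\ast,\varphi_0\rangle=0$ and $\Re\langle\varphi_0,\partial_t\varphi(0)\rangle=0$. So $f_\ast$ is not a multiple of $\varphi_0$.
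\end{proof}

Let $p=\kb\varphi\varphi$ and $q=1-p$. Since the particle number is fixed, we need these statements modulo the phase. We set
\begin{equation}\label{Qbar}
\overline\cQ_t(v)=\min_{\vartheta\in\R}\cQ_t(v+\ii\vartheta\varphi)=\cQ_t(v)-\frac{\cQ_t(v,\ii\varphi)^2}{\cQ_t(\ii\varphi)} .
\end{equation}
At any given time, the derivative of $\overline\cQ$ along a solution $v$ equals the derivative of $\cQ$ along the minimizing solution $v+\ii\vartheta\varphi$. Hence $\overline\cQ$ also satisfies Lemma~\ref{lem:unstable}(ii), as well as $\dd\overline\cQ/\dd t\le((2+\nu)/\tau+C)\overline\cQ$. For $v\perp\varphi$ we have $v=q(v+\ii\vartheta\varphi)$, and so $\overline\cQ_t(v)\ge c\|v\|_t^2$.

\section{Bogoliubov's approximation}\label{sec:bog}

From now on we fix
\[
\alpha=10^{-3}\min(\beta-\tfrac14,\tfrac14),\quad S=N^\alpha,\quad\nu=\frac\alpha{12},\quad t_1=T-S^{-49},\quad t_2=T-S^{-1}N^{-1/2},
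\]
and $f=f_{t_1}$. We consider times $t\in[t_-,t_2]$ and large $N$. We write $A\preceq B$ if $A\le C_\varepsilon N^\varepsilon B$ for every $\varepsilon>0$, uniformly in $t$. The symbol $C_N$ denotes a time-independent constant with $C_N\preceq1$. Let $\ell=N^{-\beta}/\lambda$ be the rescaled range of the interaction. Then
\begin{equation}\label{par}
L\preceq1,\quad\tau\preceq\lambda^2\le C\tau,\quad\int_{t_-}^{t_2}\frac{\dd t}{\lambda^2}\preceq1,\quad\ell\le S^{-900},\quad N\ell^4\preceq S^{-4000}\tau^{-2}.
\end{equation}
For $t\le t_1$ we have in addition $\|f\|_t\preceq\tau$ and $N^{1/2}\ell^2\le S^{-900}$.

In the rescaled variables, $W=\lambda^2w_N(x_1-x_2)$ is multiplication by $w^\ell(y_1-y_2)$, where $w^\ell=\ell^{-2}w(\cdot/\ell)$. By H\"older's and Sobolev's inequalities, and because $w$ is even,
\begin{equation}\label{wbounds}
\ell^{-2}\ind(|y_1-y_2|\le C\ell)\preceq D_1,\qquad\|w^\ell*\rho+g\rho\|\le C\ell^j\|\rho\|_{H^j}\quad(j=1,2).
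\end{equation}

As in \cite{LNSS,LNS}, we identify $L^2_{\mathrm s}(\R^{2N})$ with the sectors of at most $N$ particles in the Fock space over $\{\varphi(t)\}^\perp$. The number of excitations is $\cN=\sum_jq_j$, and we put $\cK=1+\sum_j(qDq)_j\ge\cN+1$.

For a Hermitian $k$-body operator $F$, let $[F]$ be $N$ times the average of $F_{i_1\dots i_k}$ over all tuples of distinct indices. We may assume that $F$ commutes with permutations. Let $\mathbb F$ be a sum of a bounded number of terms $[F]$ with $k\le3$. We say that $\mathbb F$ has \emph{size} $\Theta$ if each term satisfies the following condition.
\begin{itemize}
\item If $k=1$, then $\pm F\le\Theta D$ and $\|F\varphi\|\le\Theta$.
\item If $k\ge2$, then $\|F\|_{\mathrm{op}}\le\Theta N^{2\beta}$, and for every index $i$,
\begin{equation}\label{size}
|\langle\Xi,F\Xi'\rangle|\le\Theta\sum_{j\ne i}\|D_j^{1/2}\Xi\|\,\sum_{j}\|D_j^{1/2}\Xi'\| .
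\end{equation}
\end{itemize}
The \emph{symbol} of $\mathbb F$ is $e(u)=N^{-1}\langle u^{\otimes N},\mathbb Fu^{\otimes N}\rangle$, where $\|u\|=1$. For $u=\sqrt{1-\|v\|^2}\,\varphi+v$ with $v\perp\varphi$, we expand
\[
e(u)=e_0+2\Re\langle e_1,v\rangle+e_2(v)+O(\|v\|_t^3),\qquad e_2(v)=\langle v,hv\rangle+\Re\langle K,v\otimes v\rangle .
\]
Here $e_1\perp\varphi$, and we write $\|e_1\|_\ast$ for the norm dual to $\|\cdot\|_t$ on $\{\varphi\}^\perp$. For $1\le M\le N$, let
\[
\cP=N^{2\beta+2}\,\ind(\cN>M).
\]

\begin{lem}\label{lem:garding}
Let $\mathbb F$ have size $\Theta\le N^{1/2}$. Then
\begin{equation}\label{upper}
\pm\mathbb F\le C\big(N|e_0|+N^{1/2}\|e_1\|_\ast+\Theta\big)\cK .
\end{equation}
If $e_2(v)\ge\kappa\|v\|_t^2$ for all $v\perp\varphi$ and some $0<\kappa\le1$, then
\begin{equation}\label{lower}
\mathbb F\ge Ne_0+\Big(\frac\kappa2-C\Theta\sqrt{\frac MN}\Big)\cK-\frac C\kappa\big(N\|e_1\|_\ast^2+\Theta^2+1\big)-\cP .
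\end{equation}
\end{lem}

\begin{proof}
Consider one term $[F]$, and define operators between tensor powers of $\{\varphi\}^\perp$ by
\[
\langle\xi',F_{rr'}\xi\rangle=\binom kr\binom k{r'}\big\langle\xi'\otimes\varphi^{\otimes(k-r)},F\,\xi\otimes\varphi^{\otimes(k-r')}\big\rangle .
\]
Then $e_0=F_{00}$, $e_1=F_{10}$, $h=F_{11}-kF_{00}$ and $K=2F_{20}$. Let $\mathbb F_{rr'}$ be the normal-ordered operator with kernel $F_{rr'}$, which has $r$ creation and $r'$ annihilation operators. Separating the mode $\varphi$ in the second-quantized form of $[F]$ gives
\[
[F]=\sum_{r,r'=0}^kN^{1-(r+r')/2}\,\mathbb F_{rr'}\,c_{rr'}(\cN),
\]
where $c_{rr'}(n)=1+O((n+1)/N)$ and $c_{00}(n)=1-kn/N+O(n^2/N^2)$. Let $\xi,\xi'$ lie in the sectors $\cN=n$ and $\cN=n+r-r'$, respectively. Since $\|\varphi\|_t\le C$, the forms $F_{rr'}$ are bounded on $H^1$ by $C\Theta$. By the symmetry of $\xi$ and $\xi'$,
\[
|\langle\xi',\mathbb F_{rr'}\xi\rangle|\le C\Theta(n+1)^{(r+r')/2-1}\|\cK^{1/2}\xi'\|\,\|\cK^{1/2}\xi\| .
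\]
Let $\mathbb H=\dd\Gamma(h)+\frac12\big(\iint K(x,y)a_x^\ast a_y^\ast+\mathrm{h.c.}\big)$. It follows that the matrix elements of
\[
\mathbb F-Ne_0-N^{1/2}\big(a^\ast(e_1)+a(e_1)\big)-\mathbb H
\]
are bounded by $C\Theta((n+1)/N)^{1/2}\|\cK^{1/2}\xi'\|\|\cK^{1/2}\xi\|$. They are also bounded by $C\Theta N^{2\beta+1}\|\xi'\|\|\xi\|$. For $k\ge2$ this is clear, and for $k=1$ only the terms that contain $qF\varphi$ contribute to the difference. We use the second bound when both sectors lie above $M$, and the first one otherwise. Since $\cN$ changes by at most $3$, the difference lies between $\pm(C\Theta(M/N)^{1/2}\cK+\cP)$. Taking $M=N$ gives \eqref{upper}.

For \eqref{lower}, the linear term is at least $-\frac\kappa4\cK-\frac4\kappa N\|e_1\|_\ast^2$. Put $h'=h-\frac{3\kappa}4qDq$. Applying the hypothesis to $v$ multiplied by arbitrary phases gives $h'\ge\frac\kappa4qDq$ and $|\langle K,v\otimes v\rangle|\le\langle v,h'v\rangle$. By polarization, $h'^{-1/2}K\,\overline{h'}{}^{-1/2}$ is a contraction. Under this condition, \cite[Lemma~9]{NNS} states that
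\[
\dd\Gamma(h')+\frac12\Big(\iint K(x,y)a_x^\ast a_y^\ast+\mathrm{h.c.}\Big)\ge-\frac12\big\|(h'^{-1/2}\otimes1)K\big\|^2 .
\]
By \eqref{size} with $i=2$, we have $\|((qDq)^{-1/2}\otimes1)K\|\le C\Theta$. Hence $\mathbb H\ge\frac{3\kappa}4(\cK-1)-C\Theta^2/\kappa$, which proves \eqref{lower}.
\end{proof}

For $\psi\in L^2$, let $B_\psi=\kb{q\psi}\varphi+\kb\varphi{q\psi}$. The symbol of $[B_\psi]$ is $2\Re\langle\psi,v\rangle+O(\|v\|^3)$. The quantum counterpart of $\cT$ is therefore
\[
X(t)=N^{-1/2}[B_{f(t)}]=a^\ast(qf)\sqrt{1-\cN/N}+\mathrm{h.c.},\qquad t\le t_1 .
\]
A dot denotes the Heisenberg derivative in rescaled time, $\dot{\mathbb F}=\lambda^2(\partial_t\mathbb F+\ii[H_N,\mathbb F])$. We divide the evolution into two stages, with the following parameters:
\[
\begin{array}{llll}
t\le t_1:&M=S^{100},&\omega=S^{50}/\tau,&\mathsf r=\lambda^2\big((1+6\nu)/\tau+C\big),\\[2pt]
t_1<t\le t_2:\quad&M=N/S,\quad&\omega=0,\quad&\mathsf r=\lambda^2\big((2+6\nu)/\tau+C\big).
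\end{array}
\]

\begin{lem}[Lyapunov operator]\label{lem:L}
There is a family $\cL(t)$ of sums of one- and two-body operators, of class $C^1$ from $H^2$ to $L^2$, and a number $\kappa>0$ with $\kappa^{-1}\preceq1$, such that
\begin{gather}
\pm\cL\le C_N\cK,\qquad\cL\ge c\cK-C_N-\cP,\label{L1}\\
\dot\cL\le\mathsf r\cL+\nu\lambda^2\tau^{-1}\omega X^2-\kappa\cK+C_N(1+N\ell^4)+\cP,\label{L2}\\
\pm\omega(X\dot X+\dot XX)\le S^{-700}\cK+\cP .\label{L3}
\end{gather}
\end{lem}

\begin{proof}
\textbf{Step 1: Construction.}
Call a vector $\psi(t)$ \emph{regular} if $\|D\psi\|+\lambda^2\|\partial_t\psi\|\preceq1$. By \eqref{profile} and Lemma~\ref{lem:nls}, the vectors that represent the functionals $J_j$ and $\cQ_t(\cdot,\ii\varphi)$ are regular, and $q$ preserves regularity. By \eqref{Q} and \eqref{Qbar},
\[
\overline\cQ_t(v)=\mathcal H+\langle v,A_0v\rangle+\sum_j\pm\big(2\Re\langle\psi_j,v\rangle\big)^2
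\]
with finitely many regular $\psi_j$. Here $\mathcal H$ is the quadratic Taylor term of $\lambda^2E$ at $\varphi$, and
\[
\cR_tA_0\cR_t^{-1}=1+\mu-\ii b\big(Y\cdot\nabla+\tfrac12\operatorname{div}Y\big).
\]
Let $E_N(u)=\|\nabla u\|^2+\frac12\int(w_N*|u|^2)|u|^2$ be the Hartree energy. The vector $G=\lambda^2(-\Delta+w_N*|\varphi|^2)\varphi+A_0\varphi$ is regular. We define
\begin{gather*}
A=A_0-B_G+\langle\varphi,G\rangle q-\lambda^2E_N(\varphi)-\langle\varphi,A_0\varphi\rangle,\\
\cL=\lambda^2H_N+[A]+\sum_j\pm[B_{\psi_j}\otimes B_{\psi_j}] .
\end{gather*}
By the choice of $A$, the symbol $e^\cL$ of $\cL$ has $e_0=0$ and $e_1=0$. Its quadratic part is $\overline\cQ_t$, with the quadratic term of $E$ replaced by that of $E_N$.

\paragraph{Step 2: Sizes.}
The operator $H_N$ commutes with itself, and
\[
\ii[H_N,[A]]=\big[\ii[-\Delta,A]\big]+\tfrac12\big[\ii[w_{12},A_1+A_2]\big],
\]
where $w_{ij}=w_N(x_i-x_j)$. For $F=B_\psi\otimes B_\psi$,
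\[
\ii[H_N,[F]]=\big[\ii[-\Delta_1-\Delta_2,F]\big]+\frac{N-2}{N-1}\big[\ii[w_{13}+w_{23},F_{12}]\big]+\frac1{N-1}\big[\ii[w_{12},F]\big].
\]
In the rescaled variables, the one-body terms of $\cL$ and $\dot\cL$ are bounded operators or differential operators of order at most two with smooth bounded coefficients. The operators $\lambda^2(\partial_tB_\psi+\ii[-\Delta,B_\psi])$ have norm $\preceq1$. The commutator of $W$ with $(A_0)_1+(A_0)_2$ is, up to a phase, multiplication by $b(Y(y_1)-Y(y_2))\cdot\nabla w^\ell(y_1-y_2)$. Like $W$, this function is bounded by $C\ell^{-2}\ind(|y_1-y_2|\le C\ell)$. By \eqref{wbounds}, both satisfy \eqref{size}, with a derivative in either one of their two variables. This property survives composition with $q$ and $B_\psi$, which are bounded on $L^2$ and on $H^1$. Hence $\cL$ and $\dot\cL$ have size $\preceq1$.

The formulas above also show that $\dot\cL=\cL'+N^{-1}\cL''$, where both operators have size $\preceq1$ and the symbol of $\cL'$ is the $s$-derivative of $e^\cL$ along the Hartree flow.

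\paragraph{Step 3: Symbols.}
Since $e^\cL$ vanishes to second order at $\varphi(t)$ for all $t$, the symbol of $\cL'$ has $e_0=0$. Now replace $w_N$ by $-g\delta$, both in $e^\cL$ and in the flow. Then $e^\cL$ becomes $\overline\cQ_t(v)+O(\|v\|_t^3)$. In the coordinate $v$, the NLS flow agrees to first order with \eqref{lin} modulo $\ii\varphi$. So the derivative becomes $(\dd\overline\cQ/\dd s)(v)+O(\|v\|_t^3)$.

We estimate the error of this replacement. The vector $G$, the scalars in $A$ and their $s$-derivatives change by $\preceq\ell^2$. In the rescaled variables, all other errors contain a factor
\[
\int\rho_1\,(w^\ell+g\delta)*\rho_2\qquad\text{or}\qquad\int|u|^2\,Y\cdot\nabla(w^\ell+g\delta)*|u|^2 ,
\]
where each $\rho_i$ is $|u|^2$ or $\Im(\bar uBu)$, with $B=B_\psi$ or $B=q$. In the terms of order at most one in $v$, one of the two densities does not depend on $v$. It is bounded in $H^2$, and $|\varphi|^2$ is bounded in every $H^k$, up to factors $C_N$. So \eqref{wbounds} gives a factor $\ell^2$. The terms of order two are either of the same kind or contain two densities that are linear in $v$, with $H^1$ norm $\preceq\|v\|_t$. Then \eqref{wbounds} gives a factor $\ell$. Thus $|e_2(v)-\overline\cQ_t(v)|\preceq\ell\|v\|_t^2$ for $\cL$, while for $\dot\cL$
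\[
N|e_0|\preceq1,\qquad N\|e_1\|_\ast^2\preceq1+N\ell^4,\qquad\Big|e_2(v)-\frac{\dd\overline\cQ}{\dd s}(v)\Big|\preceq(\ell+N^{-1})\|v\|_t^2 .
\]

\paragraph{Step 4: Proof of \eqref{L1} and \eqref{L2}.}
Since $M/N\le S^{-1}$, Lemma~\ref{lem:garding} gives \eqref{L1}. The operator
\[
X^2=(1-N^{-1})[B_f\otimes B_f]+N^{-1}[B_f^2]
\]
has size $\preceq\tau^2$, and the symbol of $[B_f\otimes B_f]$ is $\cT(v)^2+O(\|v\|^3)$. We apply \eqref{lower} to
\[
\mathsf r\cL-\dot\cL+\ind(t\le t_1)\,CL^C\lambda^2\tau^{-3}X^2 ,
\]
which has size $\preceq1$. By the differential inequalities for $\overline\cQ$ stated after \eqref{Qbar}, the quadratic part of its symbol is at least $c\nu\lambda^2\tau^{-1}\|v\|_t^2$. Moreover $\tau/\lambda^2\preceq1$. For $t\le t_1$ we have $\tau\ge S^{-49}$, and so $CL^C\tau^{-2}\le\nu\omega$. This proves \eqref{L2}.

\paragraph{Step 5: Proof of \eqref{L3}.}
Let $t\le t_1$. By \eqref{NLS} and \eqref{lin}, we have $\lambda^2\|(\partial_t-\ii\Delta)(qf)\|\preceq\tau$. As in Step 2, $N^{1/2}\dot X$ therefore has size $\preceq\tau$, and its one-body part is bounded. Its symbol is the derivative of $\langle u,B_fu\rangle$ along the Hartree flow. Along the NLS flow this derivative would be $O(\|v\|_t^2)$, because $\cT$ is conserved and $\cT(\ii\varphi)=0$. Arguing as in Step 3, now with $f\in H^1$, we get $|e_0|\preceq\tau\ell^2$ and $\|e_1\|_\ast\preceq\tau\ell$. By \eqref{upper} and \eqref{par},
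\[
\pm\dot X\preceq\tau S^{-900}\cK .
\]
We also have $\|\cK^{1/2}X\xi\|\preceq\tau\|(\cN+1)^{1/2}\cK^{1/2}\xi\|$. On the sectors $\cN\le M+3$, these bounds give \eqref{L3}, since $\omega\tau^2M^{1/2}\le CS^{100}$. Above $M$ we use $\omega\|X\|_{\mathrm{op}}\|\dot X\|_{\mathrm{op}}\preceq S^{50}N^{2\beta+1}$.
\end{proof}

\section{From the damped to the full dynamics}\label{sec:damp}

We define the damping operator
\[
\cA=N^{-2\beta-4}\,\ee^{\varkappa\cN},\qquad\varkappa=\frac{(4\beta+8)\log N}M .
\]
It is very small for $\cN\ll M$. On the other hand,
\begin{equation}\label{PA}
\cP\le N^{-2}\cA,\qquad\cP\le N^{-2}\cA^2 .
\end{equation}

\begin{lem}\label{lem:flux}
In each stage, $|\langle\xi,\dot\cA\xi\rangle|\le\frac12\|\cA\xi\|^2+C_NM^{-1}\langle\xi,\cK\xi\rangle$ for all $\xi\in H^2_{\mathrm s}(\R^{2N})$.
\end{lem}

\begin{proof}
Since $\partial_tq=-\ii[-\Delta-g|\varphi|^2,q]$, we have $\dot\cA=\ii[\mathbb V,\cA]$, where
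\[
\mathbb V=\frac1{N-1}\sum_{i<j}\widetilde W_{ij},\qquad\widetilde W=W+g\lambda^2\big(|\varphi(x_1)|^2+|\varphi(x_2)|^2\big).
\]
Let $\mathbb V_j$, $j=1,2$, be the part of $\mathbb V$ that lowers $\cN$ by $j$. Then $[\mathbb V_j,\cA]=(\ee^{j\varkappa}-1)\cA\mathbb V_j$, and hence
\begin{equation}\label{flux}
|\langle\xi,\dot\cA\xi\rangle|\le C\varkappa\,\|\cA\xi\|\big(\|\mathbb V_1\xi\|+\|\mathbb V_2\xi\|\big).
\end{equation}
We estimate the last factor with the decomposition of \cite{Pic}. The operator $\mathbb V_1$ consists of terms $p_1p_2\widetilde Wq_1p_2$ and $p_1q_2\widetilde Wq_1q_2$, and $\mathbb V_2$ consists of terms $p_1p_2\widetilde Wq_1q_2$. By \eqref{wbounds}, we have $\|p_1p_2\widetilde Wq_1p_2\|_{\mathrm{op}}\preceq\ell^2$ and $|\widetilde W|\preceq D_1$. For $\xi$ in the sector $\cN=n$,
\[
\|q_1\xi\|^2=\frac nN\|\xi\|^2,\qquad\|D_1^{1/2}q_1q_2\xi\|^2\le\frac{Cn}{N^2}\langle\xi,\cK\xi\rangle .
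\]
Since $D^{1/2}p$ is bounded, the Cauchy--Schwarz inequality gives
\[
\|\mathbb V_j\xi\|\preceq(N^{1/2}\ell^2+n^{1/2})\|\cK^{1/2}\xi\| .
\]
We use this for $n\le M$, noting that $N\ell^4\le M$ by \eqref{par}. For $n>M$ we use $\|\mathbb V_j\|_{\mathrm{op}}\le CN^{2\beta+1}$. Thus, for general $\xi$,
\[
\|\mathbb V_j\xi\|\le C_NM^{1/2}\|\cK^{1/2}\xi\|+N^{-2}\|\cA\xi\| .
\]
Inserting this into \eqref{flux} proves the lemma.
\end{proof}

The next proposition says that a state with a sharply defined time shift stays condensed until $t_2$. Note that $T-t_2\ll N^{-1/2}$.

\begin{prop}\label{prop}
Let $t_-\le t'\le T/2$. Let $\Phi\in H^2_{\mathrm s}(\R^{2N})$ satisfy, with the operators taken at time $t'$,
\begin{equation}\label{hyp}
\|\Phi\|\le C,\qquad\langle\Phi,\cK\Phi\rangle\preceq S^{30},\qquad\|X\Phi\|^2\preceq S^{-20},\qquad\langle\Phi,\cA\Phi\rangle\le N^{-1}.
\end{equation}
Then, for large $N$ and all $t\in[t',t_2]$,
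\[
\Big\|\Big(\frac{\cN(t)+1}N\Big)^{1/2}\ee^{-\ii(t-t')H_N}\Phi\Big\|\le S^{-7}.
\]
\end{prop}

\begin{proof}
Let $\widetilde\Phi$ solve the damped equation
\[
\ii\partial_t\widetilde\Phi=(H_N-\ii\lambda^{-2}\cA)\widetilde\Phi,\qquad\widetilde\Phi(t')=\Phi .
\]
For fixed $N$, the operator $\cA$ is bounded on $L^2$ and $H^2$ and is piecewise $C^1$ in time. So $\widetilde\Phi$ exists, stays in $H^2$, and has non-increasing norm. We write $\langle\cdot\rangle$ for expectations in $\widetilde\Phi(t)$. By Lemma~\ref{lem:flux},
\begin{equation}\label{dA}
\frac{\dd}{\dd s}\langle\cA\rangle\le-\frac32\|\cA\widetilde\Phi\|^2+\frac{C_N}M\langle\cK\rangle .
\end{equation}

\paragraph{Step 1: The damping has the right sign.}
Let $\cG=\cL+C_N+\omega X^2$, with $C_N$ from \eqref{L1}. Then
\[
\cG\ge c\cK-\cP,\qquad\pm\cG\preceq S^{50}\cK .
\]
Let $\cG_j$, $|j|\le2$, be the part of $\cG$ that changes $\cN$ by $j$. Averaging the second bound over conjugations with $\ee^{\ii\vartheta\cN}$ gives $\pm(\cG_j+\cG_{-j})\preceq S^{50}\cK$. Since $\varkappa^2\preceq S^{-200}$,
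\begin{equation}\label{sign}
\tfrac12(\cA\cG+\cG\cA)=\cA^{1/2}\Big(\sum_j\cosh(j\varkappa/2)\,\cG_j\Big)\cA^{1/2}\ge-\cA\cP\ge-N^{-2}\cA^2 .
\end{equation}

\paragraph{Step 2: Kinetic energy of the damped dynamics.}
Let $\cF=\cG+\cA$, so that $\cF\ge c\cK$ by \eqref{PA}. We have
\[
\frac{\dd}{\dd s}\langle\cF\rangle=\big\langle\dot\cL+\lambda^2\tau^{-1}\omega X^2+\omega(X\dot X+\dot XX)\big\rangle-\langle\cA\cG+\cG\cA\rangle+\frac{\dd}{\dd s}\langle\cA\rangle .
\]
We insert \eqref{L2}, \eqref{L3}, \eqref{dA} and \eqref{sign}. The term $-\kappa\cK$ absorbs the small multiples of $\cK$. By \eqref{PA}, the term $-\frac32\|\cA\widetilde\Phi\|^2$ absorbs $\cP$ and $N^{-2}\cA^2$. Hence, in each stage,
\[
\frac{\dd}{\dd s}\langle\cF\rangle\le\mathsf r\langle\cF\rangle+C_N(1+N\ell^4).
\]
At $t_1$, both $\langle\cA\rangle$ and $\langle\cF\rangle$ jump downward, because $M$ increases and $\omega$ drops to zero. Initially $\langle\cF\rangle\preceq S^{30}$ by \eqref{hyp}. Gr\"onwall's lemma and \eqref{par} give
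\[
\langle\cF\rangle\preceq
\begin{cases}
S^{30}\tau^{-1-6\nu},&t\le t_1,\\
\big(S^{30}\tau_1+\tau_1^2+S^{-4000}\big)\tau^{-2-6\nu},&t_1<t\le t_2 .
\end{cases}
\]
Now $\tau_1=S^{-49}$ and $\tau^{-6\nu}\le S^{1/2}$. Therefore $\langle\cK\rangle\le S^{80}$ in the first stage, and $\langle\cK\rangle\le S^{-18}\tau^{-2}\le S^{-16}N$ in the second. In both stages, $\langle\cK\rangle\le S^{-16}N$ and $\langle\cK\rangle\le S^{-15}M$.

\paragraph{Step 3: Removing the damping.}
Integrating \eqref{dA} gives $\int\|\cA\widetilde\Phi\|^2\,\dd s\preceq S^{-15}$. The total rescaled time is $\preceq1$. By Duhamel's formula and the unitarity of $\ee^{-\ii tH_N}$,
\[
\big\|\widetilde\Phi(t)-\ee^{-\ii(t-t')H_N}\Phi\big\|\le\int\|\cA\widetilde\Phi\|\,\dd s\preceq S^{-15/2}.
\]
The claim follows, since $(\cN+1)/N\le2$ and $\langle\cN+1\rangle\le S^{-16}N$.
\end{proof}

\section{Conclusion of the proof of the main results}\label{sec:con}

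We need one more elementary estimate. For a bounded Hermitian $k$-body operator $O$ and symmetric $\xi$,
\begin{equation}\label{obs}
\big\|\big(N^{-1}[O]-\langle\varphi^{\otimes k},O\varphi^{\otimes k}\rangle\big)\xi\big\|\le C_k\|O\|_{\mathrm{op}}\Big\|\Big(\frac{\cN+1}N\Big)^{1/2}\xi\Big\| .
\end{equation}
To see this, let $P=p^{\otimes k}$ and $O'=O-\langle\varphi^{\otimes k},O\varphi^{\otimes k}\rangle$. Then $O'=(1-P)O'+PO'(1-P)$. On the sector $\cN=n$ we have $\|(1-P)\xi\|^2\le kn\|\xi\|^2/N$, and $[O']$ changes $\cN$ by at most $k$.

\begin{proof}[Proof of Theorem~\ref{thm}]
\textbf{Step 1: Decomposition of the initial state.}
Let $\Psi_0=\varphi_0^{\otimes N}$, $B=B_{f(0)}$, $X_0=X(0)$ and $\sigma_N=\|q(0)f(0)\|$. In the state $\varphi_0$, the observable $B$ takes the values $\pm\sigma_N$ with probability $1/2$ each. In the state $\Psi_0$, the observable $X_0$ is thus a normalized sum of $N$ independent random signs. By Lemma~\ref{lem:unstable}(iii), $|\sigma_N-\sigma|\le S^{-9}$. The Berry--Esseen theorem gives, for every interval $J$,
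\begin{equation}\label{BE}
\mathbb P(X_0\in J)\le C(|J|+N^{-1/2}),\qquad|\mathbb P(X_0\in J)-\mathbb P(Z\in J)|\le CS^{-9}.
\end{equation}
Fix a real function $\chi(x)=\int\hat\chi(\eta)\ee^{\ii\eta x}\dd\eta$ with $\hat\chi\in C_{\mathrm c}^\infty(\R)$ and $\int\chi=1$. Fix also a large number $Z_0$, and put $\delta=S^{-10}$. For $|z|\le Z_0$, let $t_z=N^{-1/2}z$ and
\[
\Phi_z=\delta^{-1/2}\chi\Big(\frac{X_0-z}\delta\Big)\Psi_0=\delta^{-1/2}\int\hat\chi(\eta)\,\ee^{-\ii\eta z/\delta}\,u_\eta^{\otimes N}\,\dd\eta,\qquad u_\eta=\ee^{\ii\eta B/(\delta\sqrt N)}\varphi_0 .
\]

\paragraph{Step 2: The state $\Phi_z$ satisfies \eqref{hyp} at time $t'=t_z$.}
By \eqref{BE}, $\|\Phi_z\|\le C$ and $\|(X_0-z)\Phi_z\|\le C\delta$. On the support of $\hat\chi$ we have $\|u_\eta-\varphi(t_z)\|_{H^1}\preceq\delta^{-1}N^{-1/2}$. Hence, with the operators taken at time $t_z$,
\begin{align*}
\langle u_\eta^{\otimes N},\cK u_\eta^{\otimes N}\rangle&=1+N\|qu_\eta\|_{t_z}^2\preceq S^{20},\\
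\langle u_\eta^{\otimes N},\cA u_\eta^{\otimes N}\rangle&=N^{-2\beta-4}\big(1+(\ee^\varkappa-1)\|qu_\eta\|^2\big)^N\le2N^{-2\beta-4}.
\end{align*}
The triangle inequality gives the bounds on $\cK$ and $\cA$ in \eqref{hyp}.

Near $t=0$ we have $\|f\|_{H^1}+\|\partial_tf\|_{H^{-1}}\preceq1$. So $O=B_{f(t_z)}-B$ has norm $\preceq N^{-1/4}$. Since $\cT(\partial_t\varphi)=1$,
\[
\langle\varphi(t_z),O\varphi(t_z)\rangle=-\langle\varphi(t_z),B\varphi(t_z)\rangle=-t_z+O(N^{-1}).
\]
Now \eqref{obs} gives $\|(X(t_z)-X_0+z)\Phi_z\|\preceq N^{-1/4}S^{15}$, which is much smaller than $\delta$. This proves the bound on $X$ in \eqref{hyp}.

\paragraph{Step 3: Recombination.}
Let $t\ge0$, and let $O$ be a $k$-body operator with $0\le O\le1$. All estimates below are uniform in $t$ and $O$. Define
\begin{gather*}
\mathcal O=\ee^{\ii tH_N}N^{-1}[O]\,\ee^{-\ii tH_N},\qquad\overline O(z)=\langle\varphi(t+t_z)^{\otimes k},O\varphi(t+t_z)^{\otimes k}\rangle,\\
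\mathcal I=\big\{|z|\le Z_0:\ t+t_z\le T-Z_0^{-1}N^{-1/2}\big\}.
\end{gather*}
For $z\in\mathcal I$ we have $t_z\le t+t_z\le t_2$. Proposition~\ref{prop} and \eqref{obs} give
\[
\|(\mathcal O-\overline O(z))\Phi_z\|\le CS^{-7}.
\]
We multiply by $\delta^{-1/2}=S^5$ and integrate over $\mathcal I$. With $\chi_\delta=\delta^{-1}\chi(\cdot/\delta)$, the result is
\[
\mathcal O\,(\chi_\delta*\ind_{\mathcal I})(X_0)\Psi_0=\big(\chi_\delta*(\overline O\ind_{\mathcal I})\big)(X_0)\Psi_0+O(S^{-2}).
\]
On $\mathcal I$, the function $\overline O$ is Lipschitz with constant at most $2kN^{-1/2}\sup\|\partial_t\varphi\|\preceq1$. By \eqref{BE}, the probability that $X_0$ lies within $\delta^{1/2}$ of an endpoint of $\mathcal I$ tends to zero. We may therefore remove the convolutions:
\[
\mathcal O\,\ind_{\mathcal I}(X_0)\Psi_0=(\overline O\ind_{\mathcal I})(X_0)\Psi_0+o(1).
\]
The main term on the right is orthogonal to $\ind_{\mathcal I^{\mathrm c}}(X_0)\Psi_0$, so there is no interference between the two parts of $\Psi_0$. Since $\mathcal O\ge0$,
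\[
\Tr\big(O\gamma_N^{(k)}(t)\big)=\langle\Psi_0,\mathcal O\Psi_0\rangle\ge\mathbb E\,(\overline O\ind_{\mathcal I})(X_0)-o(1)=\mathbb E\,(\overline O\ind_{\mathcal I})(Z)-o(1).
\]
The last step uses \eqref{BE} and the fact that the total variation of $\overline O\ind_{\mathcal I}$ is $\preceq1$. The last expectation is at least
\[
\Tr\big(O\overline\gamma_N^{(k)}(t)\big)-\mathbb P(|Z|>Z_0)-C/Z_0 .
\]
We take the supremum over $O$ and $t$, and then let $N\to\infty$ and $Z_0\to\infty$. This proves \eqref{main}. The second formulation follows from $\Tr|\gamma|=\Tr\gamma+2\Tr\gamma_-$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor1} and~\ref{cor2}]
Let $t',t''\to T$, with the ratio of $\tau'=T-t'$ and $\tau''=T-t''$ bounded above and below. By \eqref{blaw}, $|s(t'')-s(t')|\le C/b$. Hence \eqref{mod} and \eqref{loglog} give
\begin{equation}\label{compare}
\begin{gathered}
\frac{\lambda(t'')^2}{\lambda(t')^2}=\frac{\tau''}{\tau'}+o(1),\qquad x(t'')-x(t')=o(\lambda(t')),\\
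\theta(t'')-\theta(t')=s(t'')-s(t')+o(1).
\end{gathered}
\end{equation}
Moreover, $\pc(t)\rightharpoonup0$, and so $\|\varphi_\ast\|^2=1-m$.

In the setting of Corollary~\ref{cor1}, Theorem~\ref{thm} gives $\gamma_N^{(1)}(t_N)-\overline\gamma_N^{(1)}(t_N)\to0$ in trace norm. If $t_N$ stays away from $T$, then (i) follows from the continuity of $\varphi$. Passing to subsequences, we may assume that $t_N\to T$. By \eqref{compare}, locally uniformly in $z$,
\[
\varphi(t_N+t_z)=\ee^{\ii\phi_N(z)}\pc(t_N)+\varphi_\ast+o(1),\qquad\phi_N(z)=s(t_N+t_z)-s(t_N).
\]
The derivative of the phase is monotone and satisfies
\[
\phi_N'(z)=\frac1{\sqrt N\,\lambda(t_N+t_z)^2}=(1+o(1))\frac{\log|\log(T-t_N)|}{2\pi\sqrt N\,(T-t_N)}\longrightarrow\frac1{2\pi r}.
\]
If $r=\infty$, this proves (i). If $0<r<\infty$, then $\mathbb E\,\ee^{\ii\phi_N(Z)}\to\mathbb E\,\ee^{\ii Z/(2\pi r)}=d$. If $r=0$, then $\mathbb E\,\ee^{\ii\phi_N(Z)}\to0$ by van der Corput's lemma. This gives the formula in (ii). Since $\pc(t_N)$ and $\varphi_\ast$ are asymptotically orthogonal, the two eigenvalues converge to those of a $2\times2$ matrix with trace $1$ and determinant $m(1-m)(1-d^2)$.

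For Corollary~\ref{cor2}, let $\sqrt N(T-t_N)\to z_0\in\R$. Put $V_N=\cR_{T-N^{-1/2}}^{-1}$ and $Q^{(a)}=a^{-1/2}Q(a^{-1/2}\,\cdot)$. By \eqref{compare}, locally uniformly in $z<z_0$,
\[
\varphi(t_N+t_z)=g^{-1/2}\ee^{\ii\phi_N(z)}V_NQ^{(z_0-z)}+\varphi_\ast+o(1),
\]
where now $\phi_N(z)=s(t_N+t_z)-s(T-N^{-1/2})$. Again $\phi_N'$ is monotone and tends to infinity, so the cross terms vanish in the limit. In trace norm,
\begin{gather*}
\overline\gamma_N^{(1)}(t_N)=\mathbb P(Z<z_0)\kb{\varphi_\ast}{\varphi_\ast}+V_N\Gamma V_N^\ast+o(1),\\
\Gamma=g^{-1}\,\mathbb E\Big[\ind(Z<z_0)\,\kb{Q^{(z_0-Z)}}{Q^{(z_0-Z)}}\Big].
\end{gather*}
By \eqref{main} and the min-max principle, $\liminf_N\mu_j(\gamma_N^{(1)}(t_N))\ge\mu_j(\Gamma)$. The dilates of $Q$ have distinct exponential decay rates and are therefore linearly independent. Hence $\Gamma$ has infinite rank, and $\mu_j(\Gamma)>0$ for all $j$. If $z_0=0$, a dilation removes $\sigma$, so the eigenvalues of $(g/a^\ast)\Gamma$ are universal.
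\end{proof}

\end{document}
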